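\documentclass[conference]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\title{The Hausdorff Dimensions of\\ Dense Subgroups of Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A connected nilpotent Lie group has dense Borel subgroups of every Hausdorff dimension, whereas a simple Lie group has none of intermediate dimension. For general Lie groups, and even for solvable ones, the possible dimensions have remained unknown. This paper determines them for every connected real Lie group: $s$ occurs if and only if the Lie algebra has ideals $\fa\subseteq\fb$ with $\fb/\fa$ abelian and $\dim\fa\leqslant s\leqslant\dim\fb$. We also answer a question of de Saxc\'e on subgroups of $\R$ that are stable under multiplication by a transcendental number. The construction uses a method of Stotz and B\"olcskei, in which Hochman's theorem on self-similar measures takes the place of Diophantine approximation.
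\end{abstract}

\section{Introduction}

Erd\H os and Volkmann showed that $\R$ has Borel subgroups of every Hausdorff dimension in $[0,1]$ \cite{EV}. De Saxc\'e extended this to dense subgroups of nilpotent Lie groups, and of solvable algebraic groups defined over number fields \cite{S13}. His solvable construction depends on Diophantine properties of algebraic numbers, and he left the general case open. In particular, he asked whether a proper measurable subgroup of $\R$ of positive dimension can be stable under multiplication by a transcendental number.

In the opposite direction, dense Borel subgroups of intermediate dimension do not exist in $SU(2)$ \cite{LS}, nor in any simple Lie group \cite{S17}. He and de Saxc\'e proved a discretized product theorem for perfect Lie groups and proposed extending \cite{S17} to that class \cite[Sec.~1.3]{HS}. Their theorem assumes that the given set is large in every nontrivial quotient, which a subgroup of positive dimension need not be.

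\paragraph*{Contributions}
We determine the dimensions of dense Borel subgroups in \emph{all} connected real Lie groups, and we answer de Saxc\'e's question affirmatively for \emph{every} transcendental number. The Diophantine obstacle is removed by an idea that Stotz and B\"olcskei introduced for interference channels \cite{SB}. They take digits that are integer combinations of monomials, as in \cite{MGMK}, and apply Hochman's theorem \cite{Hoc} with a generic contraction ratio, so that the spacing of the digits never has to be estimated.

We then show that no other dimensions occur. This proof uses no sum-product or product theorem. It recovers the non-existence theorem of \cite{S17}, but not the quantitative growth estimate that is also proved there.

\paragraph*{Notation}
Hausdorff and packing dimension are written $\dim_H$ and $\dim_P$. For their standard properties, including Frostman's lemma, see \cite{Fal}. The cardinality of $\mc X$ is $|\mc X|$, and $|\mc X|_\rho$ is the least number of $\rho$-balls covering $\mc X$. The ball of radius $r$ about $0$ in a Lie algebra is $\mc B_r$. On a Lie group, $\log$ is the local inverse of $\exp$.

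\section{Setting}

Let $G$ be a connected real Lie group of dimension $d$ with Lie algebra $\g$. We fix a Euclidean norm on $\g$ and the associated left-invariant metric on $G$. Neither $\dim_H$ nor $\dim_P$ depends on this choice.

Let $\fr$ be the radical of $\g$, write $\g/\fr=\fs_1\oplus\dots\oplus\fs_q$ with $\fs_i$ simple, and let $\pi_i:\g\to\fs_i$ be the projections. For $T\subseteq\{1,\dots,q\}$ put
\[
\fb_T:=\bigcap_{i\notin T}\ker\pi_i,\qquad \fa_T:=\sum_{i\in T}\fn_i,
\]
where $\fn_i$ is the last term of the derived series of $\fb_{\{i\}}$. Thus $\fn_i$ is an ideal of $\g$ with $[\fn_i,\fn_i]=\fn_i$ and $\pi_i(\fn_i)=\fs_i$, and $\fb_T=\fa_T+\fr$.

\section{Main result}

\begin{theorem}\label{thm:main}
For $s\geqslant0$, consider the following condition:
\[
\begin{gathered}
\text{$\g$ has ideals $\fa\subseteq\fb$ such that $\fb/\fa$ is abelian}\\
\text{and }\dim\fa\leqslant s\leqslant\dim\fb.
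\end{gathered}\tag{$*$}
\]
The group $G$ has a dense Borel subgroup $\Gamma$ with $\dim_H\Gamma=s$ if and only if $(*)$ holds. In that case $\Gamma$ can be chosen $\sigma$-compact with $\dim_P\Gamma=s$. The set of all such $s$ is
\begin{equation}\label{eq:spec}
\bigcup_{T\subseteq\{1,\dots,q\}}[\dim\fa_T,\dim\fb_T].
\end{equation}
\end{theorem}
\begin{IEEEproof}
Every $s$ in \eqref{eq:spec} satisfies $(*)$, since the derived series of the solvable algebra $\fb_T/\fa_T$ gives a chain of ideals of $\g$ with abelian quotients. Section~\ref{sec:suff} constructs $\Gamma$ from $(*)$. Section~\ref{sec:nec} shows that the dimension of any dense Borel subgroup lies in \eqref{eq:spec}.
\end{IEEEproof}

For solvable $G$, the set \eqref{eq:spec} is $[0,d]$. For semisimple $G$, it consists of the dimensions of the ideals of $\g$. It is $[0,1]\cup[3,4]$ for $GL_2^+(\R)$, and $[0,3]\cup\{6\}$ for the group of rigid motions of $\R^3$.

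The existence part rests on the following result. With $F=\mathbb Q(\xi)$ and $0<s<1$, it answers the question of \cite{S13} for every transcendental $\xi$.

\begin{theorem}\label{thm:field}
For every countable subfield $F\subseteq\R$ and every $s\in[0,1]$, there is a $\sigma$-compact $F$-linear subspace $E\subseteq\R$ with $\dim_HE=\dim_PE=s$.
\end{theorem}

The proof is in Section~\ref{sec:suff}. The next two sections supply one lemma for each direction of Theorem~\ref{thm:main}.

\section{Ideals and commutators}

\begin{lemma}\label{lem:alg}
Suppose that $\Ad\lambda_1,\dots,\Ad\lambda_J$ have the same linear span as $\Ad G$. Let $n\geqslant d$ and $u,v_1,\dots,v_n\in\g\setminus\ker\pi_i$. Then $\fn_i$ is contained in the span of the vectors
\[
\ad(\Ad(\lambda_{j_n})v_n)\cdots\ad(\Ad(\lambda_{j_1})v_1)\,u,
\]
where $1\leqslant j_1,\dots,j_n\leqslant J$.
\end{lemma}
\begin{IEEEproof}
Put $U_1:=[\fn_i,u]$ and $U_{k+1}:=[\fn_i,U_k]$. These are subspaces of $\fn_i$, and $\pi_i(U_1)\neq0$. Since $\fn_i=[\fn_i,\fn_i]$, the Jacobi identity gives $U_k\subseteq U_{k+1}$. The sequence is therefore constant from $k=d$ on, so $U_n$ is an ideal of $\fn_i$. Simplicity of $\fs_i$ gives $\pi_i(U_n)=\fs_i$, whence $\fn_i=U_n+(\fn_i\cap\fr)$. Thus $\fn_i/U_n$ is both solvable and perfect, and $U_n=\fn_i$.

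In particular, every ideal of $\g$ not contained in $\ker\pi_i$ contains $\fn_i$. For each $a$, the span of the vectors $\Ad(\lambda_j)v_a$ is such an ideal. The claim now follows from $U_n=\fn_i$ by multilinearity.
\end{IEEEproof}

\section{Self-similar digit sets}

We use Hochman's theorem \cite{Hoc} in the form given in \cite[Thm.~2]{SB}.

\begin{theorem}\label{thm:hoc}
Let $W_0,W_1,\dots$ be independent and uniform on a finite set $\mc W\subseteq\R$. For all $r\in(0,1)$ outside a set of Hausdorff dimension $0$, the distribution of $\sum_kr^kW_k$ has information dimension $\min\{\log|\mc W|/\log(1/r),1\}$.
\end{theorem}

Entropy is at most the logarithm of the number of possible values. Hence the same number is a lower bound for the lower box dimension of the support $\sum_kr^k\mc W$.

\begin{lemma}\label{lem:digits}
Let $h_1,\dots,h_n\in\R$, $0<s<1$, and $\varepsilon>0$. There exist $\rho\in(0,1/4]$ and a $\rho$-separated set $\mc D\subseteq[0,1/2]$ containing $0$ such that
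\[
|\mc D|\geqslant\rho^{-s+\varepsilon},\qquad
|h_1\mc D+\dots+h_n\mc D|\leqslant\rho^{-s-\varepsilon}.
\]
\end{lemma}
\begin{IEEEproof}
Let $P_k\subseteq\R$ be the $\mathbb Q$-span of the monomials of degree at most $k$ in $h_1,\dots,h_n$. Its dimension grows at most polynomially. So for some $k$, the numbers $a:=\dim P_k$ and $b:=\dim P_{k+1}$ satisfy $b\leqslant(1+\varepsilon/4)a$. Take a basis $f_1,\dots,f_a$ of $P_k$ and set
\[
\mc W:=\Big\{\sum_{j=1}^am_jf_j:\ m_j\in\{0,\dots,N-1\}\Big\}.
\]
Then $|\mc W|=N^a$. Since $h_if_j\in P_{k+1}$, we have $|\sum_ih_i\mc W|=O(N^b)$. Fix $N\geqslant2$ so large that this is at most $|\mc W|^{1+\varepsilon/2}$.

Choose $r$ outside the exceptional set of Theorem~\ref{thm:hoc} with
\[
\sigma:=\log|\mc W|/\log(1/r)\in(s-\varepsilon/2,s).
\]
Translating and rescaling $\mc W$ affects neither these cardinalities nor box dimension. We may thus assume $0\in\mc W\subseteq[0,(1-r)/2]$.

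Put $\rho:=r^L$, and let $\mc D$ be a maximal $\rho$-separated subset of $\sum_{k=0}^{L-1}r^k\mc W$ containing $0$. Its $2\rho$-neighborhood covers $\sum_{k\geqslant0}r^k\mc W$. For large $L$ we therefore have $|\mc D|\geqslant\rho^{-\sigma+\varepsilon/2}\geqslant\rho^{-s+\varepsilon}$. Finally,
\[
\sum_ih_i\mc D\subseteq\sum_{k=0}^{L-1}r^k\sum_ih_i\mc W,
\]
and the right-hand side has at most $\rho^{-\sigma(1+\varepsilon/2)}\leqslant\rho^{-s-\varepsilon}$ elements.
\end{IEEEproof}

\section{The main ideas}

A countable dense subgroup of $G$ acts on $\fb/\fa$ by matrices with entries in a countable field $F$. To enlarge this subgroup to dimension $s$, we need a Cantor set whose dimension does not grow under $F$-linear combinations. Monomial alphabets keep these combinations small. For transcendental entries, however, the letters can be extremely close together, which threatens the lower bound on the dimension. Theorem~\ref{thm:hoc} shows that long blocks of letters are spread out regardless. Using these blocks for longer and longer lists of multipliers handles all of $F$.

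For the converse, we discretize $\Gamma$ at a scale $\delta$ and study products that fail to grow, as in \cite{Bou,S17}. We choose a word in which one letter occurs in many conjugates, separated by independent letters. This yields a single approximate group of size $\delta^{-s}$ that is almost normalized by all these conjugates of a large set.

That set contains binary trees which branch, at a positive proportion of the coarse scales, in directions with nonzero component in $\fs_i$. Here $i$ runs through a set $T$ with $\dim\fb_T\geqslant s$. Taking a commutator with an element of size $2^{-k}$ moves a tree down by $k$ levels, and Lemma~\ref{lem:alg} lets us steer its direction. Boundedly many such trees then branch in $\dim\fa_T$ independent directions at nearly all scales, which forces $s\geqslant\dim\fa_T$. The use of regularized trees in such growth arguments goes back to Bourgain \cite{Bou}.

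\section{Proof of Theorem~\ref{thm:field} and of sufficiency}\label{sec:suff}

For $s=0$ take $E=F$, and for $s=1$ take $E=\R$. Otherwise, list $F$ as $h_1,h_2,\dots$, with every element repeated infinitely often. Let $(\rho_n,\mc D_n)$ be given by Lemma~\ref{lem:digits} for $h_1,\dots,h_n$ and $\varepsilon=1/n$. Let $n(k)\to\infty$ so slowly that $\log(1/\rho_{n(k)})=o(k)$, and put
\[
\delta_k:=\prod_{j=1}^k\rho_{n(j)},\qquad
\mc C:=\sum_{k\geqslant1}\delta_{k-1}\mc D_{n(k)}.
\]
Since $\delta_k\leqslant4^{-k}$, we have $\log\delta_{k+1}/\log\delta_k\to1$. It therefore suffices to consider the scales $\delta_k$.

The digits after position $k$ contribute a number in $[0,2\delta_k/3]$. Hence two points whose digits first differ at position $k$ are at least $\delta_k/3$ apart. With independent uniform digits, an interval shorter than $\delta_k/3$ thus has probability at most
\[
\prod_{j\leqslant k}|\mc D_{n(j)}|^{-1}\leqslant\delta_k^{\,s-o(1)}.
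\]
The mass distribution principle gives $\dim_H\mc C\geqslant s$.

The compact set $\mc C_m:=h_1\mc C+\dots+h_m\mc C$ is covered by $\prod_{j\leqslant k}|\sum_{i\leqslant m}h_i\mc D_{n(j)}|$ intervals of length $O_m(\delta_k)$. As $0\in\mc D_n$, the $j$-th factor is at most $\rho_{n(j)}^{-s-1/n(j)}$ once $n(j)\geqslant m$. So $\mc C_m$ has upper box dimension at most $s$. The union $E:=\bigcup_m\mc C_m$ is the $F$-span of $\mc C$, and
\[
s\leqslant\dim_HE\leqslant\dim_PE\leqslant s.
\]
This proves Theorem~\ref{thm:field}.

Now assume $(*)$. Covering homomorphisms preserve density, $\sigma$-compactness, and both dimensions, so we may take $G$ simply connected. The connected normal subgroups $G_\fa\subseteq G_\fb$ corresponding to $\fa\subseteq\fb$ are then closed and simply connected. Hence $G_\fb/G_\fa\cong\R^k$ with $k=\dim\fb-\dim\fa$, and $G$ acts linearly on this quotient by conjugation.

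Let $\Lambda$ be a countable dense subgroup of $G$. If $k=0$, take $\Gamma=\Lambda G_\fa$. Otherwise, let $F$ be generated by the matrix entries of $\Lambda$ on $\R^k$, and take $E$ from Theorem~\ref{thm:field} with dimension $(s-\dim\fa)/k$. The preimage $\Gamma_0\subseteq G_\fb$ of $E^k$ is a $\sigma$-compact group normalized by $\Lambda$. In local coordinates it is $\R^{\dim\fa}\times E^k$. Under Cartesian products $\dim_H$ is superadditive and $\dim_P$ is subadditive, so both dimensions of $\Gamma_0$ equal $s$. The dense subgroup $\Gamma:=\Lambda\Gamma_0$ is a countable union of translates of $\Gamma_0$ and has the required properties.\hfill$\blacksquare$

\section{Condition $(*)$ is necessary}\label{sec:nec}

Let $\Gamma$ be a dense Borel subgroup, and suppose that $s:=\dim_H\Gamma$ lies outside \eqref{eq:spec}. In particular, $s>0$ and $q\geqslant1$. By density, there are $\lambda_1,\dots,\lambda_J\in\Gamma$ as in Lemma~\ref{lem:alg}. After appending copies of the identity, we may assume that
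\[
\mathbf K:=\Ad\lambda_1+\dots+\Ad\lambda_J
\]
is invertible.

\subsection{An approximate group}

Below, $\delta=2^{-N}$ runs through a sequence tending to $0$. Sets and group elements may depend on $\delta$, but stay in a bounded region. We write $a\lesssim b$ for $a\leqslant\delta^{-o(1)}b$, uniformly over the points involved.

We write $\mc X^+$ for an $O(\delta)$-neighborhood of $\mc X$, and $\mc X\preceq\mc Y$ if $\lesssim1$ left translates of $\mc Y^+$ cover $\mc X$. This relation is transitive and implies $|\mc X|_\delta\lesssim|\mc Y|_\delta$. It is preserved by conjugation and by right multiplication with a set. We write $\mc X\asymp\mc Y$ if it holds in both directions.

An \emph{approximate group} is a symmetric set $\mc H\ni1$ whose product set satisfies $\mc H^2\preceq\mc H$. Given $\mc H$, call $\mc Z$ \emph{tame} if $\mc H\mc Z\preceq\mc H$. The following facts are immediate.
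\begin{itemize}
\item Products of boundedly many tame sets are tame.
\item A tame set satisfies $|\mc Z|_\delta\lesssim|\mc H|_\delta$.
\item For fixed $k$, subsets of $(\mc H^k)^+$ are tame.
\item If $c\mc Hc^{-1}\asymp\mc H$, then $\{c\}$ and $\{c^{-1}\}$ are tame.
\end{itemize}
We also use Ruzsa's covering argument:
\begin{equation}\label{eq:ruzsa}
|\mc Z\mc X|_\delta\lesssim|\mc X|_\delta\quad\Longrightarrow\quad\mc Z\preceq\mc X\mc X^{-1}.
\end{equation}
To see this, take a maximal family of translates $z\mc X$, $z\in\mc Z$, at mutual distance greater than $2\delta$.

The next result is Tao's form of the Balog--Szemer\'edi--Gowers theorem \cite[Thm.~6.10]{Tao}.\footnote{The groups in \cite{Tao} are unimodular. Our $G$ is a closed subgroup of the unimodular group $G\ltimes\R$, where $g$ acts by $(\det\Ad g)^{-1}$. We allow approximate groups and their translates to lie in this larger group. To make $\mc H$ bounded, one may replace it by the intersection of $\mc H^2$ with a large ball.}

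\begin{theorem}\label{thm:bsg}
Let $\mc X,\mc Y$ have $\lesssim\delta^{-s}$ points, with $O(1)$ points in each $\delta$-ball. Suppose that the products $xy$ of $\gtrsim\delta^{-2s}$ pairs in $\mc X\times\mc Y$ are covered by $\lesssim\delta^{-s}$ balls of radius $\delta$. Then there are an approximate group $\mc H$ and elements $a,b$ such that $|\mc H|_\delta\lesssim\delta^{-s}$ and
\[
|\mc X\cap a\mc H|\gtrsim\delta^{-s},\qquad|\mc Y\cap\mc Hb|\gtrsim\delta^{-s}.
\]
\end{theorem}

\begin{proposition}\label{prop:group}
Fix a small $\theta>0$. Along a suitable sequence $\delta\to0$, there are an approximate group $\mc H$ with $|\mc H|_\delta\lesssim\delta^{-s}$ and a set $\mc A\subseteq\mc B_\theta$ with the following properties.
\begin{enumerate}
\item[(a)] $|\mc A|_\rho\gtrsim\rho^{-s}$ for $\delta\leqslant\rho\leqslant1$.
\item[(b)] There are $g_1,\dots,g_J\in G$ with $\|\Ad g_j-\Ad\lambda_j\|\leqslant\theta$ such that each element $g_je^{-z}e^{z'}g_j^{-1}$ with $z,z'\in\mc A$ is tame.
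\item[(c)] There is a smooth map $\psi$ from a ball containing $\mc A$ into $\mc B_\theta$, with $\|\mathrm d\psi-\mathbf K\|\leqslant\theta$, such that $\exp\psi(\mc A)$ and its inverse are tame.
\end{enumerate}
\end{proposition}
\begin{IEEEproof}
Consider the following word in $p:=J+2$ letters $x_0,\dots,x_J,t$:
\[
w(x,t):=x_0y_1\cdots y_J,\qquad y_j:=\lambda_jt\lambda_j^{-1}x_j.
\]
In exponential coordinates, its partial derivatives at the origin are the identity for each $x_j$ and $\mathbf K$ for $t$. Let the letters range over $\mc U:=\exp\mc B_r$, where $r$ is small in terms of $\theta$. Then $w$ is bi-Lipschitz in each letter.

\emph{Step 1: Discretization.}
Countably many $\Gamma$-translates of $\mc U$ cover $G$, so $\dim_H(\Gamma\cap\mc U)=s$. For small $\varepsilon>0$, Frostman's lemma gives a probability measure $\mu$ on $\Gamma\cap\mc U$ under which $\rho$-balls have mass at most $C_\varepsilon\rho^{s-\varepsilon}$.

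Given $N_0\geqslant2$, cover $\Gamma$ by balls of radii $2^{-N}$, $N\geqslant N_0$, with at most $2^{(s+\varepsilon)N}$ balls of each radius. The word $w$ maps $\Gamma^p$ into $\Gamma$. So for some $N\geqslant N_0$, the union $\mc Y$ of the balls of radius $\delta=2^{-N}$ satisfies
\[
\mu^{\otimes p}(w\in\mc Y)\geqslant N^{-2}.
\]
Partition $\mc U$ into $\delta$-cubes in exponential coordinates. If all letters but one are fixed, the condition $w\in\mc Y$ confines the remaining letter to $O(\delta^{-s-\varepsilon})$ cubes. Cubes of mass below $\delta^{s+2\varepsilon}$ therefore contribute only $O(\delta^\varepsilon)$ to this probability.

Form $\mc A_0$ by choosing one point from each of the other cubes. Let $\mc E\subseteq\mc A_0^p$ consist of the tuples whose product of cubes meets $\{w\in\mc Y\}$. Each cube has mass $O(C_\varepsilon\delta^{s-\varepsilon})$. Letting $\varepsilon\to0$, with $N_0$ growing sufficiently fast, we obtain
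\begin{equation}\label{eq:E}
|\mc A_0|\lesssim\delta^{-s},\quad|\mc E|\gtrsim\delta^{-ps},\quad|w(\mc E)|_\delta\lesssim\delta^{-s}.
\end{equation}
Moreover, for $\delta\leqslant\rho\leqslant1$, every $\rho$-ball contains $\lesssim(\rho/\delta)^s$ points of $\mc A_0$.

A \emph{line} is a subset of $\mc A_0^p$ obtained by varying one coordinate. To \emph{prune} $\mc E$, repeatedly delete lines containing fewer than $|\mc E|/(2p|\mc A_0|^{p-1})$ of its points, with this threshold fixed at the outset. At most half of $\mc E$ is lost. Afterwards, varying any $k$ coordinates of a point of $\mc E$ yields $\gtrsim\delta^{-ks}$ points of $\mc E$.

\emph{Step 2: One coset for each $x_j$.}
For $j=0,\dots,J$ in turn, do the following. Prune $\mc E$, pick one of its points, and vary $x_j$ together with an adjacent letter $x_{j\pm1}$. By \eqref{eq:E} and Theorem~\ref{thm:bsg}, there is an approximate group $\mc H_j$ with $|\mc H_j|_\delta\lesssim\delta^{-s}$ such that a coset $a_j\mc H_j$ contains $\gtrsim\delta^{-s}$ of the values of $x_j$. For $j=J$, we use here that $\mc Hb=b(b^{-1}\mc Hb)$.

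Each of these values occurs in $\gtrsim\delta^{-(p-1)s}$ tuples. We can thus restrict $\mc E$ to $x_j\in a_j\mc H_j$ and retain \eqref{eq:E}. After the last restriction, prune once more.

\emph{Step 3: Comparing neighbors.}
We claim that at every point of $\mc E$,
\begin{equation}\label{eq:match}
\mc H_{j-1}\asymp y_j\mc H_jy_j^{-1},\qquad1\leqslant j\leqslant J.
\end{equation}
Put $\tau:=\lambda_jt\lambda_j^{-1}$. Varying $(x_{j-1},x_j)$ gives $\gtrsim\delta^{-2s}$ pairs $(u,v)$. By \eqref{eq:E}, for $\gtrsim\delta^{-s}$ of them the products $u\tau v$ lie in a single $\delta$-ball. Fix one such pair $(u_0,v_0)$, and let $\mc X$ be the set of the corresponding elements $u_0^{-1}u$.

Each $u$ occurs in $O(1)$ of these pairs, so $|\mc X|_\delta\gtrsim\delta^{-s}$. We have $\mc X\subseteq\mc H_{j-1}^2$, and $u_0^{-1}u$ is within $O(\delta)$ of
\[
\tau v_0v^{-1}\tau^{-1}=y_j(x_j^{-1}v_0)(v^{-1}x_j)y_j^{-1}\in y_j\mc H_j^4y_j^{-1}.
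\]
Let $\mc H'$ be either side of \eqref{eq:match}. Then $\mc X\subseteq(\mc H'^4)^+$, so \eqref{eq:ruzsa} gives $\mc H'\preceq\mc X\mc X^{-1}\preceq\mc H'$. This proves the claim.

\emph{Step 4: Varying $t$.}
Put $\mc H:=\mc H_J$. Fix $(x,t_0)\in\mc E$, and let $b_j:=y_{j+1}\cdots y_J$, evaluated at this point. By \eqref{eq:match}, $b_j^{-1}\mc H_jb_j\asymp\mc H$.

Let $\mc A_1:=\{t:(x,t)\in\mc E\}$. For $t,t'\in\mc A_1$, apply \eqref{eq:match} at both $(x,t)$ and $(x,t')$. It follows that
\[
c:=x_j^{-1}\lambda_jt^{-1}t'\lambda_j^{-1}x_j
\]
satisfies $c\mc H_jc^{-1}\asymp\mc H_j$. Hence $b_j^{-1}cb_j$ is tame. This gives (b) for any $\mc A\subseteq\log\mc A_1$, with $g_j:=b_j^{-1}x_j^{-1}\lambda_j$, which is within $O(r)$ of $\lambda_j$.

For $t\in\mc A_1$, varying $x_J$ gives a set $\mc X_t\subseteq\mc H^2$ with $|\mc X_t|_\delta\gtrsim\delta^{-s}$ and $w(x,t)\mc X_t\subseteq w(\mc E)$. By \eqref{eq:E}, a maximal family of these translates at mutual distance greater than $2\delta$ has $\lesssim1$ members. So there is a $t_1$ such that
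\[
w(x,t_1)^{-1}w(x,t)\in(\mc H^4)^+
\]
for $\gtrsim\delta^{-s}$ values $t\in\mc A_1$. Let $\mc A$ consist of their logarithms. The bound on the number of points of $\mc A_0$ in a ball gives (a). Finally, (c) holds with
\[
\psi(z):=\log\big(w(x,t_1)^{-1}w(x,e^z)\big),\qquad z\in\mc B_r,
\]
since $\psi=O(r)$ and $\mathrm d\psi=\mathbf K+O(r)$.
\end{IEEEproof}

\subsection{Trees}

A \emph{tree} with finite level set $\mc S\subseteq\mathbb Z$ is a map $z:\{0,1\}^{\mc S}\to\g$. Suppose that $k$ is the smallest level at which $\omega$ and $\omega'$ differ, and that $\omega_k=1$. We then call $2^k(z(\omega)-z(\omega'))$ a \emph{branching vector} at level $k$. Levels can be discarded by fixing the corresponding coordinates.

We may choose the norm so that, as a Euclidean space, $\g$ is the orthogonal sum of $\fr,\fs_1,\dots,\fs_q$. For a constant $M$, define the compact sets
\[
\mc V_i:=\{v\in\g:\ \|v\|\leqslant M,\ \|\pi_iv\|\geqslant1/M\}.
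\]
Fix $\gamma>0$ such that $(s-4\gamma,s)$ contains no integer.

\begin{lemma}\label{lem:tree}
There are $M\geqslant1$ and $\kappa\in(0,1)$, depending only on $\g$ and $s$, such that the following holds for large $L$. Let $\mc A\subseteq\mc B_1$ satisfy $|\mc A|_{2^{-L}}\geqslant2^{(s-\gamma)L}$. Then there is a set $T$ with $\dim\fb_T\geqslant s$ such that, for each $i\in T$, $\mc A$ contains a tree with at least $\kappa L$ levels, all in $[\kappa L,L]$, whose branching vectors lie in $\mc V_i$.
\end{lemma}
\begin{IEEEproof}
Fix an integer $m_0\geqslant(d+q)/\gamma$ and put $\nu:=\lfloor L/m_0\rfloor$. Use coordinates adapted to the orthogonal sum. For $0\leqslant j\leqslant\nu$, generation $j$ consists of the dyadic cubes of side $2^{-jm_0}$ that meet $\mc A$. The cubes of generation $\nu$ are the leaves. Keep only the unit cube with the most leaves.

For $j=\nu-1,\dots,0$, do the following. In each cube of generation $j$, sort the surviving children by the parities of their $d$ grid coordinates, and keep the class with the most leaves. Label the cube by the set of those $i$ for which its remaining children do not all have the same $\pi_i$-image. Then keep only the cubes whose label is the one, $T_j$, that accounts for the most leaves.

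Each generation costs a factor of at most $2^{d+q}\leqslant2^{\gamma m_0}$ in the number of leaves. A surviving cube of generation $j$ has at most $2^{m_0\dim\fb_{T_j}}$ children. Hence
\[
\frac1\nu\sum_{j<\nu}\dim\fb_{T_j}\geqslant s-2\gamma-o(1).
\]
Let $T$ consist of those $i$ that lie in at least $\gamma\nu/(qd)$ of the $T_j$. Then $T_j\subseteq T$ for all but $\gamma\nu/d$ values of $j$. So $\dim\fb_T\geqslant s-3\gamma-o(1)$, and the choice of $\gamma$ gives $\dim\fb_T\geqslant s$.

Given $i\in T$, keep two children with different $\pi_i$-images whenever $i\in T_j$, and one child otherwise. Pick a point of $\mc A$ in each leaf. By the parity condition, different $\pi_i$-images are at least $2^{-(j+1)m_0}$ apart. We obtain a tree with levels $jm_0$, for those $j$ with $i\in T_j$. Its branching vectors lie in $\mc V_i$ for $M:=\max\{\sqrt d,2^{m_0}\}$. Discarding the smaller half of the levels finishes the proof.
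\end{IEEEproof}

The counting argument in the next proof is taken from \cite{PST}.

\begin{lemma}\label{lem:mono}
Given $\theta>0$ and $m\in\mathbb N$, there is a $\kappa'>0$ with the following property. Every tree with level set $\mc S$ and branching vectors in $\mc V_i$ contains a tree whose branching vectors are all within $\theta$ of a single $u\in\mc V_i$. Its level set $\mc S'\subseteq\mc S$ lies in one residue class modulo $m$ and satisfies $|\mc S'|\geqslant\kappa'|\mc S|$.
\end{lemma}
\begin{IEEEproof}
Take a multiple $m'$ of $m$ with $2M2^{-m'}\leqslant\theta/2$. Keep only the levels in the most frequent class modulo $m'$, and let $n\geqslant|\mc S|/m'$ be their number. Branching vectors belonging to the same node now differ by at most $\theta/2$. Fix a $\theta/2$-net of $\mc V_i$, with $C$ points. Color each node by a net point within $\theta$ of all its branching vectors.

The \emph{weight} of a color is the expected number of nodes of that color on a uniformly random path from the root to a leaf. Some color $u$ has weight at least $n/C$. Call a set of levels \emph{attainable} if some subtree of full depth branches at all its nodes on these levels, nowhere else, and only at nodes of color $u$.

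We show by induction that weight $w$ gives at least $2^w$ attainable sets. In depth $0$ the empty set is attainable. Otherwise, let the two subtrees below the root have weights $w_0,w_1$ and families of attainable sets $\mc F_0,\mc F_1$. Every set in $\mc F_0\cup\mc F_1$ is attainable, which gives at least $2^{(w_0+w_1)/2}$ sets. If the root has color $u$, its level can also be added to every set in $\mc F_0\cap\mc F_1$. We then get $|\mc F_0|+|\mc F_1|\geqslant2^{1+(w_0+w_1)/2}$ sets, as required.

For $\alpha>0$ small in terms of $C$, fewer than $2^{n/C}$ sets of levels have size below $\alpha n$. Hence $\kappa':=\alpha/m'$ works.
\end{IEEEproof}

\subsection{Filling the scales}

The order in which the constants are chosen matters. Take $M$ and $\kappa$ from Lemma~\ref{lem:tree}. Choose $\varepsilon,\eta>0$ with
\[
(1-\varepsilon)^3(\lfloor s\rfloor+1)>s,\qquad(d+1+2/\kappa)\eta\leqslant\varepsilon/2,
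\]
and put $n_0:=\lceil2/(\kappa\eta)\rceil$.

Suppose that for each $i$ in a nonempty set $T$ we are given $n\in[d,n_0]$ and $u,v_1,\dots,v_n\in\mc V_i$, all depending on $i$. Form the vectors
\begin{equation}\label{eq:dir}
\ad(\Ad(\lambda_{j_n})v_n)\cdots\ad(\Ad(\lambda_{j_1})v_1)\,\mathbf Ku
\end{equation}
for all $i\in T$ and all $j_1,\dots,j_n$. The map $\mathbf K$ is invertible and preserves $\ker\pi_i$, so $\pi_i\mathbf Ku\neq0$. By Lemma~\ref{lem:alg}, the span of these vectors contains $\fa_T$. Hence $D:=\dim\fa_T$ of them, say $e_1,\dots,e_D$, are linearly independent.

The data range over finitely many compact sets. There is therefore a single $c\in(0,1)$ such that the vectors \eqref{eq:dir} always have norm at most $1/c$, and the $e_b$ can always be selected with
\begin{equation}\label{eq:indep}
\Big\|\sum_{b=1}^Da_be_b\Big\|\geqslant c\max_b|a_b|\quad\text{for all }a\in\R^D.
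\end{equation}
Next, choose a multiple $m$ of $\lceil1/\kappa\rceil!$ so large that
\[
R:=\lfloor c^22^m/(16d)\rfloor\geqslant2^{(1-\varepsilon)m}.
\]
Finally, take $\theta$ small in terms of all these constants. Constants implied by $O(\cdot)$ below are independent of $\theta$ and $N$.

Apply Proposition~\ref{prop:group}, and put $L:=\lfloor\eta N\rfloor$ and $L_1:=(d+2/\kappa)L$. By (a), Lemma~\ref{lem:tree} applies to $\mc A$ for large $N$. It gives a set $T$ with $\dim\fb_T\geqslant s$, and trees with level sets $\mc S_i$ for $i\in T$. Since $s$ lies outside \eqref{eq:spec}, we must have
\[
D=\dim\fa_T\geqslant\lfloor s\rfloor+1.
\]
Inside these trees, Lemma~\ref{lem:mono} gives trees $z_i$ with level sets $\mc S_i'$ and directions $u_i$, where $|\mc S_i'|\geqslant\kappa'\kappa L$.

\emph{Step 1: Shifting a tree.}
Let $\beta_i:=\gcd\mc S_i$. Then $\beta_i\leqslant1/\kappa$, so $\beta_i$ divides $m$. Call the multiples of $\beta_i$ in $[L_1,N]$ the \emph{$i$-shifts}.

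Erd\H os and Graham \cite{EG} proved that if $a_1<\dots<a_k$ are positive integers with greatest common divisor $1$, then every integer exceeding $2a_{k-1}\lfloor a_k/k\rfloor-a_k$ is a nonnegative integer combination of them. Apply this to $\mc S_i/\beta_i$. Since $L_1\geqslant2L/\kappa$, every $i$-shift has a representation
\[
\ell=k_1+\dots+k_n,\qquad k_a\in\mc S_i.
\]
Here $d\leqslant n\leqslant n_0$, because $\mc S_i\subseteq[\kappa L,L]$.

Fix such a representation. For each $a$, fix a branching vector $v_a=2^{k_a}(\xi_a'-\xi_a)\in\mc V_i$ at level $k_a$, with $\xi_a,\xi_a'\in\mc A$. Given $j_1,\dots,j_n$, put
\begin{align*}
y_a&:=\log\big(g_{j_a}e^{-\xi_a}e^{\xi_a'}g_{j_a}^{-1}\big)\\
&\phantom{:}=2^{-k_a}\big(\Ad(\lambda_{j_a})v_a+O(\theta)\big).
\end{align*}
The analytic map $\chi_y(z):=\log(e^ye^ze^{-y}e^{-z})$ vanishes when $y=0$ or $z=0$, and its quadratic part is $[y,z]$. Hence $\chi_y(z)=O(\|y\|\|z\|)$ and
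\[
\mathrm d\chi_y(z)=\ad y+O\big(\|y\|(\|y\|+\|z\|)\big).
\]
Put $\varphi:=\chi_{y_n}\circ\dots\circ\chi_{y_1}\circ\psi$. Since $\|y_a\|=O(2^{-\kappa L})\to0$, the chain rule shows that, for large $N$, the derivative $2^\ell\,\mathrm d\varphi$ is everywhere within $O(\theta)$ of the linear map applied to $u$ in \eqref{eq:dir}.

After relabeling its levels, $\varphi\circ z_i$ is therefore a tree with level set $\mc S_i'+\ell$. Its branching vectors are within $O(\theta)$ of the vector \eqref{eq:dir} with $u=u_i$, which we call its direction. Its points have norm $o(1)$. Their exponentials are words of bounded length in the elements $e^{y_a}$ and the elements of $\exp\psi(\mc A)$, so they form a tame set by (b) and (c).

\emph{Step 2: Covering most levels.}
Call the multiples of $m$ in $[L_1+L,N]$ \emph{targets}. For large $N$ there are at least $(1-\varepsilon)N/m$ of them. If $k$ is a target and $k'\in\mc S_i'$, then $k-k'$ is an $i$-shift. A uniformly random $i$-shift $\ell$ thus satisfies $k\in\mc S_i'+\ell$ with probability at least
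\[
|\mc S_i'|/N\geqslant\kappa'\kappa\eta/2.
\]
Choose $Q$ independent $i$-shifts for each $i\in T$. Call a target \emph{good} if, for every $i\in T$, it lies in $\mc S_i'+\ell$ for one of the chosen $i$-shifts $\ell$. For a sufficiently large $Q$, independent of $N$, some choice makes at least a fraction $1-\varepsilon$ of the targets good. Fix such a choice.

Take $R$ copies of the tree from Step 1 for every $i\in T$, every chosen $i$-shift, and every $(j_1,\dots,j_n)$. The total number $P$ of copies is bounded independently of $N$. Let $\mc Z$ be the product of their exponentials, in a fixed order. Then $\mc Z$ is tame, so
\begin{equation}\label{eq:upper}
|\mc Z|_\delta\lesssim\delta^{-s}.
\end{equation}

\emph{Step 3: Counting points of $\mc Z$.}
For each good target $k$, select one shift covering $k$ for each $i\in T$. Among the corresponding trees, select $D$ whose directions $e_1,\dots,e_D$ satisfy \eqref{eq:indep}.

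Assign an arbitrary vector $a_k\in\{0,\dots,R\}^D$ to each good $k$. Set $\omega_k=1$ in the first $a_{k,b}$ copies of the $b$-th tree selected for $k$, and set all remaining coordinates in all copies to $0$. This determines one point in each copy, say $\zeta_1,\dots,\zeta_P$, and an element $e^{\zeta_1}\cdots e^{\zeta_P}$ of $\mc Z$.

Consider two assignments $a,a'$ that first differ at $k$. The copies whose coordinates first differ at level $k$ contribute
\[
2^{-k}\Big(\sum_b(a_{k,b}-a_{k,b}')e_b+O(dR\theta)\Big)
\]
to $\sum_l(\zeta_l-\zeta_l')$. At each later good level $k'$, at most $dR$ copies differ for the first time, each by at most $2^{1-k'}/c$. Together these contribute at most
\[
4dR\,2^{-m-k}/c\leqslant c\,2^{-k}/4.
\]
By \eqref{eq:indep} and the choice of $\theta$, we obtain
\[
\Big\|\sum_l(\zeta_l-\zeta_l')\Big\|\geqslant\frac c2\,2^{-k},\quad
\sum_l\|\zeta_l-\zeta_l'\|=O(2^{-k}).
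\]
All these points have norm $o(1)$, and $P$ is bounded. On this region, the partial derivatives of $\log(e^{\zeta_1}\cdots e^{\zeta_P})$ differ from the identity by $o(1)$. For large $N$, the two elements of $\mc Z$ are therefore at least $c\,2^{-k}/4\geqslant c\delta/4$ apart.

There are at least $(1-\varepsilon)^2N/m$ good targets. Consequently,
\[
|\mc Z|_\delta\gtrsim R^{D(1-\varepsilon)^2N/m}\geqslant\delta^{-(1-\varepsilon)^3D}.
\]
Since $(1-\varepsilon)^3D>s$, this contradicts \eqref{eq:upper}. Hence $s$ lies in \eqref{eq:spec}, and Theorem~\ref{thm:main} is proved.\hfill$\blacksquare$

Measurability of $\Gamma$ entered only through Frostman's lemma. Theorem~\ref{thm:main} therefore holds for analytic subgroups as well.

\end{document}
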